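\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title[The Minimal Volume of Hyperk\"ahler Manifolds]
{The Growth Rate of the Minimal Volume\\of Hyperk\"ahler Manifolds}
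\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a compact irreducible hyperk\"ahler manifold $X$ of dimension $2n$. We prove that $L^{2n} > (n/12)^n$, with no hypothesis on the deformation type or the second Betti number. This is optimal up to the value of the constant $12$. We also bound the denominator of the Fujiki constant, and we obtain the inequalities $c_2(X)L^{2n-2} \le 72\,L^{2n}$ and $\int_X \sqrt{\td_X} \ge (n+1)55^{-n}$. As an application, no holomorphic symplectic manifold of sufficiently large dimension $2n$ embeds in $\PP^{4n}$. The proofs combine the wheeling relation for $\sqrt{\td_X}$, $p$-adic interpolation, and Gaussian averages of curvature forms.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $X$ be a compact irreducible hyperk\"ahler manifold of dimension $2n$, abbreviated as an \emph{IHS manifold}. Thus $X$ is a simply connected compact K\"ahler manifold whose holomorphic two-forms are the multiples of one symplectic form. Its primitive integral Beauville--Bogomolov--Fujiki form $q_X$ and its Fujiki constant $c_X \in \Q_{>0}$ are related by
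\begin{equation}\label{eq:fujiki}
  \int_X h^{2n} = c_X\, q_X(h)^n, \qquad h \in H^2(X,\R).
\end{equation}
We write $V_n$ for the least volume $L^{2n}$ of an ample line bundle on an IHS manifold of dimension $2n$.

For the other two kinds of factors in the Beauville--Bogomolov decomposition, the growth of the minimal volume is easy to determine. It equals $m!$ for abelian varieties of dimension $m$. It stays bounded for Calabi--Yau manifolds, since the double cover of $\PP^m$ branched along a smooth hypersurface of degree $2m+2$ has a polarization of volume two. In all known deformation types of IHS manifolds, $q_X$ is even and $c_X/(2n-1)!!$ equals $1$ or $n+1$. The least volume among these types is $(2n)!/n!$, attained by polarizations of square two on manifolds of $\mathrm{K3}^{[n]}$ type. To our knowledge, it was not known whether $V_n$ tends to infinity.

Two constraints on $c_X$ hold for every $X$. The first comes from the number
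\[
  A_X = \int_X \sqrt{\td_X}.
\]
Hitchin and Sawon~\cite{HS} showed that $A_X > 0$, and Jiang~\cite[Corollary~5.5]{Jiang} showed that $A_X < 1$ for $n \ge 2$. For K3 surfaces, $A_X = 1$. By Nieper~\cite[Proposition~10 and formula~(5.18)]{Nieper}, there is a positive rational number $m_X$ such that the form $\lambda_X = q_X/m_X$ satisfies
\begin{equation}\label{eq:nieper}
  \frac{1}{(2n)!}\int_X h^{2n} = A_X\,\lambda_X(h)^n, \qquad
  \lambda_X(h)\int_X c_2(X)\,h^{2n-2} = \frac{12}{2n-1}\int_X h^{2n}.
\end{equation}
The known values of $m_X$ are $(n+1)/2$ and $(n+3)/2$. The second constraint is the integrality of the Euler characteristics of line bundles.

From the second constraint, Debarre~\cite[Sections~3--4]{Debarre} deduced that
\[
  c_X \ge \frac{(2n)!}{2^nC_n}, \qquad m_X < 2\,C_n^{1/n} \qquad (n \ge 2).
\]
Here $C_n$ is the greatest common divisor of the Vandermonde determinants of $n+1$ perfect squares, which equals $\prod_{k=1}^n \frac{(2k)!}{2}$; see~\cite{Bhargava}. The first bound tends to zero, and the second grows faster than exponentially. Better bounds have required information on the lattice. If $q_X$ represents all large even integers, then $(2n-1)!!$ divides $c_X$~\cite[Section~3]{Debarre}. If $l$ and $h$ are integral classes with $q_X(l) = 0$, then Debarre, Huybrechts, Macr\`i, and Voisin~\cite[Lemma~2.2]{DHMV} showed that $(2n-1)!!$ divides $c_X\,q_X(l,h)^n$, but this leaves the factor $q_X(l,h)$ uncontrolled. The finiteness of deformation types with $b_2 \ge 5$ in each dimension~\cite[Corollary~1.3]{EM} gives no estimate as $n$ grows.

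Our main result determines $V_n^{1/n}$ up to a bounded factor.

\begin{theorem}\label{thm:main}
Let $X$ be an IHS manifold of dimension $2n$, and let $h \in H^2(X,\Z)$ satisfy $q_X(h) > 0$. Then
\begin{equation}
  \int_X h^{2n} \ge \frac{(2n)!}{(6n)^n} > \Bigl(\frac{n}{12}\Bigr)^n.
\end{equation}
In particular, $n/12 < V_n^{1/n} \le 2n$ for every $n \ge 1$.
\end{theorem}

The inequality comes from a divisibility statement, Proposition~\ref{prop:divisibility}. For instance, every prime $p$ with $n+2 < p \le 2n$ divides $\int_X h^{2n}$. We do not determine the exact value of $V_n$, which is expected to be $(2n)!/n!$; see Remark~\ref{rem:limit}.

\begin{corollary}\label{cor:fujiki}
Let $X$ be an IHS manifold of dimension $2n$.
\begin{enumerate}
  \item[\textup{(i)}] We have $c_X > (n/24)^n$ and $m_X \le 12n$.
  \item[\textup{(ii)}] Every ample line bundle $L$ on $X$ satisfies $c_2(X)L^{2n-2} \le 72\,L^{2n}$.
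\end{enumerate}
\end{corollary}

Manifolds of $\mathrm{K3}^{[n]}$ type show that only the numerical constants can be improved. Part~(ii) has no analogue for Calabi--Yau manifolds: for a hypersurface of degree $m+2$ in $\PP^{m+1}$, the corresponding ratio is $\binom{m+2}{2}$.

To remove the assumptions of irreducibility and simple connectedness, we make the Hitchin--Sawon inequality quantitative.

\begin{theorem}\label{thm:symplectic}
Let $n \ge 1$.
\begin{enumerate}
  \item[\textup{(i)}] Every IHS manifold $X$ of dimension $2n$ satisfies $A_X \ge (n+1)55^{-n}$.
  \item[\textup{(ii)}] If a projective manifold of dimension $2n$ carries a holomorphic symplectic form, then every ample line bundle $L$ on it satisfies $L^{2n} > (n/1000)^n$.
\end{enumerate}
\end{theorem}

Exponential decay in part~(i) cannot be avoided, since $A_X = (n+3)^n/(4^nn!)$ for $\mathrm{K3}^{[n]}$.

Van de Ven~\cite{VdV} proved that an abelian variety of dimension $m \ge 3$ does not embed in $\PP^{2m}$. Our bounds give the symplectic counterpart in large dimension.

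\begin{theorem}\label{thm:embedding}
An IHS manifold of dimension $2n$ does not embed in $\PP^{4n}$ if $n \ge 192$. The same holds for every compact holomorphic symplectic manifold of dimension $2n$ if $n \ge 16000$.
\end{theorem}

To prove Theorem~\ref{thm:main}, we write $\int_X \td_X e^{jh} = P(j^2)$, where $P$ has degree $n$ and leading coefficient $\int_X h^{2n}/(2n)!$. Riemann--Roch makes $P$ integral at the squares. These fill only about half of the residue classes modulo a prime, and they allow a leading coefficient as small as $2/(2n)!$. We obtain further values by rescaling one of the two factors in $\td_X = \sqrt{\td_X}\cdot\sqrt{\td_X}$. The resulting integral is again a value of $P$, and it is the index of a class in $K$-theory with coefficients in $\Z_p$. For $p \ge 5$, the new values fill all but two residue classes, whatever the lattice $H^2(X,\Z)$ may be. Lagrange interpolation then bounds the denominator of the leading coefficient.

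For Theorem~\ref{thm:symplectic}(i), we write the top Chern--Weil forms of $\td_X$ and $\sqrt{\td_X}$ as limits of Gaussian averages of nonnegative polynomials. The sign comes from the pairing of curvature eigenvalues, which Fu, Wang, Wang, and Zheng~\cite[Proposition~2.5]{FWWZ} used for Segre forms. We compare the two averages by hypercontractivity.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:integrality} constructs the additional integral values of the Riemann--Roch polynomial.
Section~\ref{sec:volume} carries out the interpolation and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:fujiki}.
Section~\ref{sec:gaussian} contains the curvature argument and the proof of Theorem~\ref{thm:symplectic}.
Section~\ref{sec:embedding} bounds the degree of an $m$-fold with $c_1 = 0$ in $\PP^{2m}$ and deduces Theorem~\ref{thm:embedding}.

\section{Integral Values of the Riemann--Roch Polynomial}\label{sec:integrality}

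We evaluate a rescaled Todd genus in terms of the Riemann--Roch polynomial. We then show that this genus is integral at every prime not dividing the scaling factor.

Throughout this section, $X$ is an IHS manifold of dimension $2n$. Its odd rational Chern classes vanish, so we may write its Chern roots as $\pm x_1, \ldots, \pm x_n$. Let $v_k \in H^{4k}(X,\Q)$ be the components of $\sqrt{\td_X}$, with $v_{-1} = 0$, and set
\begin{equation}\label{eq:vs}
  v(s) = \sum_{k=0}^n s^{2k}v_k = \prod_{i=1}^n \frac{sx_i/2}{\sinh(sx_i/2)}.
\end{equation}
Thus $v(1)^2 = \td_X$.

If $\alpha \in H^{4n-4c}(X,\Q)$ is a polynomial in the Chern classes, then $\int_X \alpha h^{2c}$ is a constant multiple of $\lambda_X(h)^c$ for $h \in H^2(X,\R)$. This is the generalized Fujiki relation~\cite[Corollary~23.17]{GHJ}. In particular, there is a polynomial $Q_X \in \Q[t]$ of degree $n$ such that
\begin{equation}
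  \int_X \td_X e^h = Q_X(\lambda_X(h)).
\end{equation}
Its leading coefficient is $A_X$, and $Q_X(0) = \chi(X,\OO_X) = n+1$.

Scale the symplectic form $\sigma$ so that $\lambda_X(\sigma + \bar\sigma) = 1$. Let $L_\sigma$ denote cup product with $\sigma$, and let $\Pi$ act on $H^{p,q}(X)$ by $p-n$. There is a unique operator $\Lambda$ with $[L_\sigma,\Lambda] = \Pi$ and $[\Pi,\Lambda] = -2\Lambda$. It commutes with cup product by $\bar\sigma$, and it satisfies
\begin{equation}\label{eq:sl2}
  \Lambda(\sigma^{c+1}w) = \sigma^{c+1}\Lambda w + (c+1)(n-p-c)\,\sigma^c w, \qquad w \in H^{p,q}(X);
\end{equation}
see~\cite[Section~2]{Jiang}. We use the following theorem of Jiang~\cite[Corollary~3.19]{Jiang}:
\begin{equation}\label{eq:wheeling}
  \Lambda v_k = \bar\sigma\, v_{k-1} \qquad \text{for all } k \ge 0.
\end{equation}
It rests on the wheeling theorem~\cite{BLT} and on the work of Hitchin--Sawon and Nieper.

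\begin{proposition}\label{prop:rescaled}
For every $s > 0$ and every $h \in H^2(X,\R)$,
\begin{equation}\label{eq:rescaled}
  \int_X v(s)\,v(1)\,e^h = s^n\, Q_X\!\left(\frac{\lambda_X(h) + (s-1)^2}{s}\right).
\end{equation}
\end{proposition}

For $h = 0$, this is a reformulation of Nieper's formula for $Q_X$~\cite[Theorem~5.2]{Nieper}. We derive the general case directly from~\eqref{eq:wheeling}.

\begin{proof}
For the Poincar\'e pairing on even cohomology, $L_\sigma$ is self-adjoint and $\Pi$ is skew-adjoint. The adjoint of $\Lambda$ therefore satisfies the two relations defining $\Lambda$. By uniqueness, $\Lambda$ is self-adjoint.

Put $I_{a,b} = \int_X v_av_b(\sigma\bar\sigma)^{n-a-b}$, and let $a,b,c \ge 0$ satisfy $a+b+c = n$. Then $n-2b-c = a-b$, so \eqref{eq:sl2} and~\eqref{eq:wheeling} give
\begin{equation}\label{eq:recursion}
  \begin{aligned}
    I_{a-1,b} &= \int_X (\Lambda v_a)\,v_b\,\sigma^{c+1}\bar\sigma^c
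      = \int_X v_a\,\bar\sigma^c\,\Lambda(\sigma^{c+1}v_b) \\
      &= I_{a,b-1} + (c+1)(a-b)\,I_{a,b}.
  \end{aligned}
\end{equation}
Consider the homogeneous polynomial
\[
  \Phi(x,y,z) = \sum_{a+b+c=n} \frac{I_{a,b}}{(c!)^2}\,x^ay^bz^c.
\]
The generalized Fujiki relation and our choice of $\sigma$ yield
\[
  \int_X v_av_b\,\frac{h^{2c}}{(2c)!}
  = \lambda_X(h)^c \int_X v_av_b\,\frac{(\sigma+\bar\sigma)^{2c}}{(2c)!}
  = \lambda_X(h)^c\,\frac{I_{a,b}}{(c!)^2}.
\]
Hence the left-hand side of~\eqref{eq:rescaled} equals $\Phi(s^2,1,\lambda_X(h))$, and $Q_X(z) = \Phi(1,1,z)$.

Comparing the coefficients of $x^ay^bz^c$, we see that~\eqref{eq:recursion} is equivalent to
\[
  \bigl(x\,\partial_x - y\,\partial_y - (x-y)\,\partial_z\bigr)\Phi = 0.
\]
The flow of this vector field multiplies $x$ by $e^\tau$, multiplies $y$ by $e^{-\tau}$, and preserves $x+y+z$. Taking $e^\tau = 1/s$ and then using homogeneity, we obtain
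\[
  \Phi(s^2,1,z) = \Phi\bigl(s,s,z+(s-1)^2\bigr) = s^n\,\Phi\!\left(1,1,\frac{z+(s-1)^2}{s}\right). \qedhere
\]
\end{proof}

The next lemma uses the square root, available for symplectic bundles, of Bott's cannibalistic class; compare~\cite{Adams}.

\begin{lemma}\label{lem:ktheory}
If $s$ is an odd positive integer and $h \in H^2(X,\Z)$, then
\[
  \int_X v(s)\,v(1)\,e^h \in \Z[1/s].
\]
\end{lemma}
\begin{proof}
Set $\gamma_i = e^{x_i} + e^{-x_i} - 2$, and let $e_k(\gamma)$ be the elementary symmetric polynomials in $\gamma_1,\ldots,\gamma_n$. We have
\[
  \sum_{p=0}^{2n} y^p\ch(\Omega_X^p) = \prod_{i=1}^n\bigl((1+y)^2 + y\gamma_i\bigr)
  = \sum_{k=0}^n e_k(\gamma)\,y^k(1+y)^{2n-2k}.
\]
By induction on $k$, each $e_k(\gamma)$ is an integral linear combination of the classes $\ch(\Omega_X^p)$.

Since $s$ is odd, the expression
\[
  \frac{\sinh(sx_i/2)}{\sinh(x_i/2)} = 1 + \sum_{k=1}^{(s-1)/2}\bigl(e^{kx_i} + e^{-kx_i}\bigr)
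\]
is a polynomial in $\gamma_i$ with integer coefficients and constant term $s$. Consequently,
\[
  \frac{v(s)}{v(1)} = \prod_{i=1}^n \frac{s\sinh(x_i/2)}{\sinh(sx_i/2)}
\]
is a symmetric power series in the $\gamma_i$ with coefficients in $\Z[1/s]$. Its terms of degree greater than $n$ vanish on $X$. It is therefore a polynomial in the $e_k(\gamma)$ over $\Z[1/s]$, and hence a $\Z[1/s]$-linear combination of Chern characters of vector bundles $F$.

Finally, $v(s)v(1) = \td_X \cdot\, v(s)/v(1)$. Each number $\int_X \ch(F)\,e^h\td_X$ is an integer by the Atiyah--Hirzebruch integrality theorem~\cite{AH}, applied to the tensor product of $F$ with a smooth line bundle of first Chern class $h$.
\end{proof}

For a prime $p$ and $\nu \in \Q_p$, define
\begin{equation}\label{eq:valueset}
  S_p(\nu) = \left\{ \frac{j^2 + \nu(s-1)^2}{s} \;:\; j \in \Z_p,\ s \in \Z_p^\times \right\} \subset \Q_p.
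\end{equation}

\begin{proposition}\label{prop:values}
Let $h \in H^2(X,\Z)$ satisfy $q_X(h) \ne 0$. Set $\nu = 1/\lambda_X(h) \in \Q$ and $P(t) = Q_X(t/\nu)$. Then $P$ has leading coefficient $\int_X h^{2n}/(2n)!$, and $P(S_p(\nu)) \subset \Z_p$ for every prime $p$.
\end{proposition}
\begin{proof}
The leading coefficient is $A_X\lambda_X(h)^n$, so the first assertion follows from~\eqref{eq:nieper}. Apply Proposition~\ref{prop:rescaled} and Lemma~\ref{lem:ktheory} to the class $jh$, where $j \in \Z$. For every odd positive integer $s$ prime to $p$, we obtain
\[
  P\!\left(\frac{j^2 + \nu(s-1)^2}{s}\right) \in \Z[1/s] \subset \Z_p.
\]
These pairs $(j,s)$ are dense in $\Z_p \times \Z_p^\times$, and the assertion follows by continuity.
\end{proof}

\section{Interpolation and the Volume Bound}\label{sec:volume}

We show that a translate of $S_p(\nu)$ contains almost all residue classes modulo $p$, uniformly in $\nu$. This bounds the denominator of the leading coefficient of $P$ at each prime, and an estimate for sums over primes completes the proof of the main theorem.

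\begin{lemma}\label{lem:cosets}
Let $p \ge 5$ be a prime and let $\nu \in \Q_p$. Then some translate of $S_p(\nu)$ contains at least $p-2$ cosets of $p\Z_p$ in $\Z_p$.
\end{lemma}
\begin{proof}
A number $t$ lies in $S_p(\nu)$ precisely when the equation
\begin{equation}\label{eq:conic}
  j^2 = ts - \nu(s-1)^2
\end{equation}
has a solution in $\Z_p \times \Z_p^\times$. We distinguish three cases.

Suppose that $\ord_p\nu > 0$. For $t \in \Z_p^\times$, take $s = t$. The right-hand side of~\eqref{eq:conic} is congruent to $t^2$ modulo $p$, so it is a square in $\Z_p$. Thus $S_p(\nu) \supset \Z_p^\times$.

Suppose that $\ord_p\nu = 0$, and let $t \in \Z_p$ satisfy $t \not\equiv 0, -4\nu \pmod p$. The right-hand side of~\eqref{eq:conic} is a quadratic polynomial in $s$ whose leading coefficient $-\nu$ and discriminant $t(t+4\nu)$ are units. Modulo $p$, the equation therefore defines a conic with smooth projective closure, which has $p+1$ rational points. At most two of them lie at infinity, and at most two have $s = 0$. Since $p \ge 5$, there is an affine point with $s \ne 0$, and it lifts by Hensel's lemma. Thus $t \in S_p(\nu)$.

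Suppose that $\ord_p\nu < 0$, and take $j = 0$. The derivative of $(s-1)^2/s$ at $s = 2$ is the unit $3/4$. By Hensel's lemma, this function maps $2 + p\Z_p$ onto $\frac12 + p\Z_p$. Hence $S_p(\nu) \supset \nu/2 + p\nu\Z_p \supset \nu/2 + \Z_p$.
\end{proof}

The following estimate is standard in the theory of integer-valued polynomials; see~\cite{Bhargava}. We include the short proof.

\begin{lemma}\label{lem:interpolation}
Let $F \in \Q_p[t]$ have degree $n$ and leading coefficient $a$. Assume that $F$ takes values in $\Z_p$ on $N \ge 1$ cosets of $p\Z_p$ in $\Z_p$. Then
\[
  \ord_p a \ge -\sum_{i \ge 0}\left\lfloor \frac{n}{Np^i} \right\rfloor.
\]
\end{lemma}
\begin{proof}
Let $t_0 < t_1 < \cdots$ be the nonnegative integers in these cosets. Since $t_{k+N} = t_k + p$, we have $t_k \equiv t_l \pmod{p^{i+1}}$ if and only if $k \equiv l \pmod{Np^i}$. For fixed $k \in \{0,\ldots,n\}$, at most $\lfloor n/(Np^i) \rfloor$ other indices $l \in \{0,\ldots,n\}$ satisfy this congruence. The claim now follows from Lagrange's formula
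\[
  a = \sum_{k=0}^n \frac{F(t_k)}{\prod_{0 \le l \le n,\ l \ne k}(t_k - t_l)}. \qedhere
\]
\end{proof}

We define the positive integer
\begin{equation}\label{eq:Dn}
  D_n = \prod_p p^{w_p(n)}, \qquad
  w_p(n) =
  \begin{cases}
    \ord_p\bigl((2n)!\bigr), & \text{if } p = 2,3,\\[1mm]
    \displaystyle\sum_{i \ge 0}\left\lfloor \frac{n}{(p-2)p^i} \right\rfloor, & \text{if } p \ge 5.
  \end{cases}
\end{equation}
Only primes $p \le n+2$ contribute to the product.

\begin{proposition}\label{prop:divisibility}
Let $X$ be an IHS manifold of dimension $2n$. Then
\[
  \int_X h^{2n} \in \frac{(2n)!}{D_n}\,\Z \quad \text{for all } h \in H^2(X,\Z),
  \qquad \text{and} \qquad
  c_X \in \frac{(2n)!}{2^nD_n}\,\Z.
\]
\end{proposition}
\begin{proof}
We may assume that $q_X(h) \ne 0$. Let $a = \int_X h^{2n}/(2n)!$. We must show that $\ord_p a \ge -w_p(n)$ for every prime $p$. For $p = 2,3$, this holds because $\int_X h^{2n}$ is an integer.

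Let $p \ge 5$, and let $P$ be as in Proposition~\ref{prop:values}. By Lemma~\ref{lem:cosets}, there is $t_* \in \Q_p$ such that $P(t+t_*)$ takes values in $\Z_p$ on $p-2$ cosets. Its leading coefficient is still $a$, so Lemma~\ref{lem:interpolation} applies with $N = p-2$.

Since the bilinear form of $q_X$ is primitive, the greatest common divisor of the values $q_X(h)$ is $1$ or $2$. Hence $2^n$ is an integral linear combination of the numbers $q_X(h)^n$. The second assertion follows from the first and~\eqref{eq:fujiki}.
\end{proof}

\begin{lemma}\label{lem:Dn}
For every $n \ge 1$, we have $D_n \le (6n)^n$.
\end{lemma}
\begin{proof}
The values $D_1,\ldots,D_6$ are $2$, $24$, $720$, $5760$, $725760$, and $43545600$, and they satisfy the inequality. In general, $w_2(n) \le 2n$ and $w_3(n) \le n$. Summing the geometric series in~\eqref{eq:Dn} gives
\[
  D_n^{1/n} \le B(n+2), \qquad \text{where } B(x) = 12\prod_{5 \le p \le x} p^{\frac{p}{(p-1)(p-2)}}.
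\]
Direct evaluation yields
\[
  \begin{array}{c|cccccccc}
    x & 7 & 11 & 13 & 17 & 19 & 23 & 29 & 31 \\ \hline
    \lceil B(x) \rceil & 37 & 50 & 64 & 78 & 94 & 110 & 125 & 141
  \end{array}
\]
Since $B$ is constant between consecutive primes, this proves $B(n+2) \le 6n$ for $7 \le n \le 29$.

Now let $n \ge 30$. We write
\[
  \frac{p\log p}{(p-1)(p-2)} = \frac{\log p}{p} + \varepsilon_p,
  \qquad \varepsilon_p = \frac{(3p-2)\log p}{p(p-1)(p-2)}.
\]
The sum of $\varepsilon_p$ over the primes $5 \le p \le 31$ is less than $0.762$. For $p \ge 37$, we have $\varepsilon_p < 3.21\,(\log p)/p^2$. Summing over all odd integers, we find
\[
  \sum_{p \ge 37}\varepsilon_p < \frac{3.21}{2}\int_{35}^\infty \frac{\log x}{x^2}\,dx < 0.21.
\]
Thus $\sum_{p \ge 5}\varepsilon_p < 0.98$. By Rosser and Schoenfeld~\cite[formula~(3.23)]{RS},
\[
  \sum_{p \le x}\frac{\log p}{p} < \log x - 1.3325 + \frac{1}{\log x} \qquad \text{for } x \ge 32.
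\]
Combining these estimates, we obtain
\[
  \log\frac{B(n+2)}{n} < \log 12 - \frac{\log 2}{2} - \frac{\log 3}{3} + \log\frac{32}{30} - 1.3325 + \frac{1}{\log 32} + 0.98.
\]
The right-hand side is less than $1.78$, and $1.78 < \log 6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number $\int_X h^{2n}$ is positive by~\eqref{eq:fujiki}. Proposition~\ref{prop:divisibility}, Lemma~\ref{lem:Dn}, and the inequality $(2n)! > (2n/e)^{2n}$ give
\[
  \int_X h^{2n} \ge \frac{(2n)!}{D_n} \ge \frac{(2n)!}{(6n)^n} > \Bigl(\frac{2n}{3e^2}\Bigr)^n > \Bigl(\frac{n}{12}\Bigr)^n.
\]
Ample classes have positive square, so $V_n > (n/12)^n$. A polarization of square two on a manifold of $\mathrm{K3}^{[n]}$ type gives $V_n \le (2n)!/n! \le (2n)^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fujiki}]
Proposition~\ref{prop:divisibility} and Lemma~\ref{lem:Dn} give $c_X \ge (2n)!/(12n)^n > (n/24)^n$. Since $A_X \le 1$, equation~\eqref{eq:nieper} implies $m_X^n = (2n)!\,A_X/c_X \le (12n)^n$. This proves~(i).

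Let $h = c_1(L)$. Theorem~\ref{thm:main}, the first identity in~\eqref{eq:nieper}, and $A_X \le 1$ give
\begin{equation}\label{eq:lambdalower}
  \lambda_X(h) \ge \frac{1}{6n}.
\end{equation}
By the second identity in~\eqref{eq:nieper}, the ratio $c_2(X)L^{2n-2}/L^{2n}$ is at most $72n/(2n-1) \le 72$.
\end{proof}

\begin{remark}\label{rem:limit}
If $P$ were integral on all of $\Z_p$ for every $p$, we could replace $D_n$ by $n!$ and conclude that $V_n = (2n)!/n!$. Proposition~\ref{prop:values} does not go this far. For example, if $p$ is odd and $-\nu$ is a nonsquare unit, then every nonzero element of $S_p(\nu)$ has even valuation.
\end{remark}

\section{Gaussian Averages of Curvature}\label{sec:gaussian}

We compare $\int_X \td_X$ with $\int_X \sqrt{\td_X}$ through a pointwise inequality between Chern--Weil forms. The resulting lower bound for $A_X$ controls the ratio of the volume of a line bundle to its Euler characteristic. This ratio is unchanged by \'etale covers, which lets us pass to arbitrary symplectic manifolds.

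On a K\"ahler manifold $(X,\omega)$, let $\Theta$ be the Chern curvature of $T_X$. For $u \in T_{X,x}$, define the real $(1,1)$-form
\begin{equation}\label{eq:eta}
  \eta_u = \frac{i}{2\pi}\langle \Theta u,u \rangle.
\end{equation}
The following lemma is the eigenvalue argument of~\cite[proof of Proposition~2.5]{FWWZ}, applied to linear combinations of these forms.

\begin{lemma}\label{lem:paired}
Let $\omega$ be the K\"ahler form of a hyperk\"ahler metric in dimension $2n$. For all $u_1,\ldots,u_r \in T_{X,x}$ and $a_1,\ldots,a_r \in \R$, the form $\eta = \sum_l a_l\eta_{u_l}$ satisfies $(-1)^n\eta^{2n} \ge 0$.
\end{lemma}
\begin{proof}
Work in a unitary frame. By the K\"ahler symmetry $R_{i\bar jk\bar l} = R_{k\bar li\bar j}$, the Hermitian matrix of $\eta$ is a fixed real multiple of the transpose of $S = \sum_l a_l\,\Theta(u_l,\bar u_l)$. The endomorphism $S$ lies in $\mathfrak{sp}(2n,\C)$ because the symplectic form is parallel. Thus the eigenvalues of $\eta$ relative to $\omega$ are real and have the form $\pm\mu_1,\ldots,\pm\mu_n$. It follows that $(-1)^n\eta^{2n} = \mu_1^2\cdots\mu_n^2\,\omega^{2n}$.
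\end{proof}

We recall a standard consequence of hypercontractivity. Let $F$ be a real polynomial of degree at most $k$ in independent standard Gaussian variables. Then $\|F\|_r \le (r-1)^{k/2}\|F\|_2$ for $r > 2$; see~\cite[Chapter~5]{Janson}. Interpolating the $L^2$ norm between the $L^1$ and $L^r$ norms gives $\|F\|_2 \le (r-1)^{kr/(2r-4)}\|F\|_1$. Letting $r \to 2$, we find $\|F\|_2 \le e^k\|F\|_1$. Therefore
\begin{equation}\label{eq:hyper}
  \|F\|_{9/8} \le \|F\|_1^{7/9}\,\|F\|_2^{2/9} \le e^{2k/9}\,\|F\|_1.
\end{equation}

The Gaussian representation in the next proof is a finite-dimensional version of L\'evy's area formula, which underlies the probabilistic treatment of the $\hat A$-genus in~\cite{Bismut}.

\begin{proof}[Proof of Theorem~\ref{thm:symplectic}\textup{(i)}]
Fix a hyperk\"ahler metric on $X$. For a finite sequence $a = (a_1,\ldots,a_{2K})$ of positive numbers, set
\[
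  Z(a) = \int_X \prod_{l=1}^{2K}\prod_{j=1}^n \frac{1}{1 + a_l^2x_j^2}.
\]
We use the two sequences
\[
  a_{2k-1} = a_{2k} = \frac{1}{2\pi k}, \qquad a'_l = \frac{1}{\pi l}.
\]
By the product formula for $\sinh$ and~\eqref{eq:vs},
\begin{equation}\label{eq:limits}
  \lim_{K \to \infty} Z(a) = \int_X \td_X = n+1, \qquad
  \lim_{K \to \infty} Z(a') = \int_X v(2) = 4^nA_X.
\end{equation}

Fix $x \in X$. Let $g = (g_1,\ldots,g_{2K})$ consist of independent random vectors in $T_{X,x} \simeq \C^{2n}$, each with density $\pi^{-2n}e^{-|u|^2}$. The entries of $\Theta$ commute and are nilpotent, so the Gaussian integral formula gives
\[
  \EE\exp(z\,\eta_{g_l}) = \det\Bigl(1 - z\,\frac{i}{2\pi}\Theta\Bigr)^{-1}.
\]
The right-hand side is the Chern--Weil form of $\prod_j (1 - z^2x_j^2)^{-1}$. We set $z = ia_l$, multiply over $l$, and take the component of top degree. This yields
\begin{equation}\label{eq:Zaverage}
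  Z(a) = \int_X (\EE F_a)\,\omega^{2n}, \qquad
  F_a(g)\,\omega^{2n} = \frac{(-1)^n}{(2n)!}\Bigl(\sum_{l=1}^{2K} a_l\eta_{g_l}\Bigr)^{2n}.
\end{equation}
The same holds for $a'$. Both $F_a$ and $F_{a'}$ are polynomials of degree at most $4n$ in the real coordinates of $g$, and both are nonnegative by Lemma~\ref{lem:paired}.

Put $\beta_k = (2k-1)/(2k)$. The polynomial $F_a$ is obtained from $F_{a'}$ by replacing each $g_{2k-1}$ with $\sqrt{\beta_k}\,g_{2k-1}$. A change of variables gives $\EE F_a = \EE(\rho F_{a'})$, where
\[
  \rho(g) = \prod_{k=1}^K \beta_k^{-2n}\exp\Bigl(-\frac{|g_{2k-1}|^2}{2k-1}\Bigr).
\]
We compute
\[
  \EE\rho^9 = \prod_{k=1}^K\left(\frac{k^9}{(k-\frac12)^8(k+4)}\right)^{2n}
  \le \bigl(\Gamma(\tfrac12)^8\,\Gamma(5)\bigr)^{2n} = (24\pi^4)^{2n}.
\]
Here each factor is at least one by the AM--GM inequality, and the infinite product is evaluated by Euler's product formula for $\Gamma$.

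H\"older's inequality and~\eqref{eq:hyper} now give
\[
  \EE F_a \le \|\rho\|_9\,\|F_{a'}\|_{9/8} \le (576\,\pi^8e^8)^{n/9}\,\|F_{a'}\|_1.
\]
Since $F_{a'} \ge 0$, we have $\|F_{a'}\|_1 = \EE F_{a'}$. The constant is independent of $x$ and $K$. Integrating over $X$ and applying~\eqref{eq:limits}, we conclude that
\[
  n+1 \le \bigl(4\,(576\,\pi^8e^8)^{1/9}\bigr)^nA_X \le 55^nA_X. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ratio}
Let $L$ be an ample line bundle on an IHS manifold $X$ of dimension $2n$. Then
\[
  0 < \chi(X,L) \le (500n)^n\,\frac{L^{2n}}{(2n)!}.
\]
\end{lemma}
\begin{proof}
By Jiang~\cite[Proposition~A.1 and Remark~2.2]{Debarre}, the polynomial $Q_X$ is a nonnegative linear combination of the polynomials
\[
  U_k(t) = \sum_{j=0}^k\binom{k+j+1}{2j+1}t^j, \qquad 0 \le k \le n,
\]
which satisfy $U_k(2\cosh\theta - 2) = \sum_{j=0}^k e^{(2j-k)\theta}$. For $n = 1$, we simply have $Q_X = U_1$. In particular, $Q_X(t) > 0$ for $t > 0$, and $Q_X(t)/t^n$ is decreasing there.

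Since $2\cosh\theta - 2 \ge \theta^2$, we have $U_k(t) \le U_k(0)\,e^{n\sqrt t}$ for $t \ge 0$ and $k \le n$. Hence $Q_X(t) \le (n+1)e^{n\sqrt t}$. Put $\lambda = \lambda_X(c_1(L))$. By~\eqref{eq:lambdalower} and Theorem~\ref{thm:symplectic}(i),
\[
  \frac{(2n)!\,\chi(X,L)}{L^{2n}} = \frac{Q_X(\lambda)}{A_X\lambda^n}
  \le \frac{(n+1)\,e^{\sqrt{n/6}}\,(6n)^n}{A_X} \le \bigl(330\,e^{1/\sqrt6}\,n\bigr)^n.
\]
The lemma follows because $330\,e^{1/\sqrt6} < 500$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symplectic}\textup{(ii)}]
Call the manifold $Y$. By the decomposition theorem~\cite{Beauville}, there is a finite \'etale cover $T \times X_1 \times \cdots \times X_r \to Y$, where $T$ is an abelian variety and $X_i$ is an IHS manifold of dimension $2n_i$. Calabi--Yau factors of dimension at least three do not occur, since they carry no holomorphic forms of degree one or two.

By the K\"unneth formula, the pullback of $c_1(L)$ is the sum of the classes of ample line bundles $L_T, L_1, \ldots, L_r$ on the factors. The Euler characteristic and the normalized volume $L^{\dim}/(\dim)!$ are both multiplicative under products. Both are multiplied by the degree of an \'etale cover, and they agree on $T$. Thus $\chi(Y,L)$ is a positive integer, and Lemma~\ref{lem:ratio} gives
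\[
  \frac{(2n)!\,\chi(Y,L)}{L^{2n}} = \prod_{i=1}^r\frac{(2n_i)!\,\chi(X_i,L_i)}{L_i^{2n_i}}
  \le \prod_{i=1}^r(500n_i)^{n_i} \le (500n)^n.
\]
Therefore $L^{2n} \ge (2n)!/(500n)^n > \bigl(n/(125e^2)\bigr)^n > (n/1000)^n$.
\end{proof}

\section{Embeddings in Twice the Dimension}\label{sec:embedding}

Van de Ven's argument rests on the fact that an abelian variety of dimension $m$ in $\PP^{2m}$ has degree $\binom{2m+1}{m}$. We show that this number is an upper bound whenever the first Chern class vanishes, and we compare it with our lower bounds.

\begin{proposition}\label{prop:degree}
Let $Y \subset \PP^{2m}$ be a smooth projective variety of dimension $m$ and degree $d$. If $c_1(Y) = 0$ in $H^2(Y,\R)$, then
\[
  d \le \binom{2m+1}{m}.
\]
\end{proposition}

For $m = 3$, Kanazawa~\cite[Theorem~5.15]{Kanazawa} proved the bound $d \le 34$ for Calabi--Yau threefolds, improving the bound $d \le 41$ of Kapustka and Kapustka~\cite{KK}.

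\begin{proof}
Let $H = \OO_Y(1)$ and $h = c_1(H)$, and define Segre classes by $s(F) = c(F)^{-1}$. The normal bundle of $Y$ has total Chern class $(1+h)^{2m+1}s(T_Y)$. The self-intersection formula therefore reads
\begin{equation}\label{eq:doublepoint}
  d^2 = \sum_{j=0}^m\binom{2m+1}{m-j}\int_Y s_j(T_Y)\,h^{m-j}.
\end{equation}
Let $J^1H$ be the bundle of first jets of $H$, and set
\[
  E = J^1H \oplus H, \qquad E_0 = (\Omega_Y \oplus \OO_Y^{\oplus 2}) \otimes H.
\]
The bundle $E$ has rank $m+2$ and is globally generated, because $H$ is very ample. It has a filtration with associated graded bundle $E_0$. By the formula for Segre classes of a twist~\cite[Example~3.1.1]{Fulton}, the right-hand side of~\eqref{eq:doublepoint} equals $\int_Y s_m(E^\vee)$. This is the top self-intersection of the nef line bundle $\OO(1)$ on the bundle $\PP(E)$ of one-dimensional quotients. Asymptotic Riemann--Roch and the filtration give
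\begin{equation}\label{eq:asymptotic}
  d^2 = \lim_{k \to \infty}\frac{h^0(Y,\Sym^kE)}{k^{2m+1}/(2m+1)!}
  \le \limsup_{k \to \infty}\frac{h^0(Y,\Sym^kE_0)}{k^{2m+1}/(2m+1)!}.
\end{equation}

Let $\omega$ be the Ricci-flat K\"ahler form in the class $h$, and give $H$ a metric with Chern form $\omega$. These choices induce a metric on $\OO_{\PP(E_0)}(1)$. A point of $\PP(E_0)$ is represented by a unit vector $(u,w) \in T_{Y,y} \oplus \C^2$. At this point, the Chern form splits into vertical and horizontal parts as
\[
  \Xi = \omega_{\mathrm{FS}} + (\omega - \eta_u),
\]
where $\eta_u$ is defined by~\eqref{eq:eta} and each fiber has Fubini--Study volume one; see~\cite[Section~2]{Diverio}. Ricci-flatness means that $\eta_u$ has trace zero relative to $\omega$. On the open set $U$ where $\Xi$ is positive definite, the AM--GM inequality therefore gives $(\omega - \eta_u)^m \le \omega^m$.

By the holomorphic Morse inequality in degree zero~\cite{Demailly}, the right-hand side of~\eqref{eq:asymptotic} is at most $\int_U \Xi^{2m+1}$. Hence
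\[
  d^2 \le \binom{2m+1}{m}\int_U (\omega - \eta_u)^m \wedge \omega_{\mathrm{FS}}^{m+1}
  \le \binom{2m+1}{m}\int_Y \omega^m = \binom{2m+1}{m}\,d. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
A holomorphic symplectic manifold has trivial canonical bundle. If it has dimension $2n$ and degree $d$ in $\PP^{4n}$, then Proposition~\ref{prop:degree} gives
\[
  d \le \binom{4n+1}{2n} < 16^n.
\]
For an IHS manifold, Theorem~\ref{thm:main} gives $d > (n/12)^n$, so $n < 192$. In general, Theorem~\ref{thm:symplectic}(ii) gives $d > (n/1000)^n$, so $n < 16000$.
\end{proof}

\begin{remark}
The thresholds in Theorem~\ref{thm:embedding} are not optimal. For the known deformation types, $d \ge (2n)!/n!$, and Proposition~\ref{prop:degree} excludes an embedding as soon as $n \ge 10$. Some restriction on $n$ is necessary, as K3 surfaces of degree six in $\PP^4$ show. Moreover, a fourfold of generalized Kummer type with a polarization of square two satisfies~\eqref{eq:doublepoint}, since $126 \cdot 36 - 36 \cdot 108 + 648 = 36^2$.
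\end{remark}

\renewcommand{\bibliofont}{\small}
\end{document}
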